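# An efficient approximation scheme for stochastic load balancing with arbitrary distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In stochastic load balancing, independent jobs of random size are assigned to machines before their sizes are revealed, and the goal is to minimize the expected maximum load. Kleinberg, Rabani and Tardos gave a constant-factor approximation in 1997. Approximation schemes have been known for exponential and Poisson jobs on identical machines, but not for general distributions. We give a deterministic efficient polynomial-time approximation scheme (EPTAS) for arbitrary distributions. It also handles arbitrary machine speeds and a bounded number of unrelated machine types.

## 1. Introduction

There are $n$ jobs and $m$ machines. Machine $i$ has a speed $s_i>0$ and a type $\tau(i)\in[\kappa]$. Job $j$ has a random size $Z_{\tau j}\ge0$ for each type $\tau$, and takes time $X_{ij}=Z_{\tau(i)j}/s_i$ on machine $i$. Different jobs are independent. The input $I$ lists the machines and the values and probabilities of each $Z_{\tau j}$, all as rationals.

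The makespan of an assignment $\sigma:[n]\to[m]$ is
$$M(\sigma)=\max_i\sum_{j:\sigma(j)=i}X_{ij},$$
and $\mathrm{OPT}=\min_\sigma\mathbb E M(\sigma)$. *Related* machines are the case $\kappa=1$. *Identical* machines also have equal speeds.

### Previous results

- For arbitrary distributions, Kleinberg, Rabani and Tardos [KRT] gave an $O(1)$-approximation on identical machines. Gupta, Kumar, Nagarajan and Shen [GKNS] extended this to unrelated machines.
- On identical machines, Goel and Indyk [GI] gave a PTAS for exponential jobs and a 2-approximation for Poisson jobs. De, Khanna, Li and Nikpey [DKLN] improved the latter to an EPTAS. See also [IS].
- For deterministic jobs, Jansen and Maack [JM] gave an EPTAS in the machine model above.

See [AGIOS] for a 2026 account of this literature. To my knowledge, no PTAS was known even for weighted Bernoulli jobs on identical machines.

### The new result

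**Theorem 1.** There is a deterministic algorithm that, given $I$ and $\varepsilon>0$, returns an assignment $\sigma$ with $\mathbb E M(\sigma)\le(1+\varepsilon)\mathrm{OPT}$. It runs in time $f(\varepsilon,\kappa)\,|I|^{O(1)}$, where $f$ is computable and the exponent is an absolute constant.

This settles the approximability of the problem on identical and related machines. The deterministic case is strongly NP-hard, so there is no FPTAS unless P = NP. Some restriction on the types is also necessary: for unbounded $\kappa$, any ratio below $3/2$ is NP-hard [LST]. The function $f$ is very large, and we do not optimize it.

The theorem extends to distributions of infinite support whenever one can efficiently compute finitely supported $Z'_{\tau j}$ with $\mathbb E|Z_{\tau j}-Z'_{\tau j}|\le\varepsilon\,\mathbb EZ_{\tau j}/n$. Such a replacement changes the value of every assignment by a factor within $1\pm\varepsilon$.

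### Method

Our starting point is the work of Cohen, Keller, Mirrokni and Zadimoghaddam [CKMZ] on chance-constrained bin packing. They replace a chance constraint by a concave function of two additive statistics, $\sum\mu_j+c\sqrt{\sum b_j}$. They show that it behaves like a linear size on jobs with a common ratio $b_j/\mu_j$. One way to read this is through the identity
$$\sum_j\mu_j+c\sqrt{\textstyle\sum_j b_j}=\inf_{\lambda>0}\Big[\sum_j\Big(\mu_j+\frac{\lambda b_j}2\Big)+\frac{c^2}{2\lambda}\Big].$$
Once a machine chooses its own slope $\lambda$, its risk constraint is linear in its jobs.

We extend this principle to arbitrary distributions. Each machine chooses a *template*, a constant-size system of linear constraints that certifies its tail probabilities. Probabilities of order $1/m$ matter, so constant additive error is useless. We achieve multiplicative error $1+\varepsilon$ and additive error $1/N$, up to a small shift of the threshold, with only $\operatorname{polylog}N$ templates (Proposition 7).

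A mixed integer program then gives each machine two templates: a fine one with $N\approx m$ and a coarse one with $N=\operatorname{polylog}m$. Only the coarse counts need to be integral, which leaves $\operatorname{poly}(\log\log m)$ integer variables.

Several tools are borrowed:

- Truncation and effective sizes come from [KRT], and machine-dependent slopes appear in [GKNS].
- Compound Poisson approximation, with additive error, was used for stochastic optimization by Li and Yuan [LY].
- Our LP rounding follows Bonifaci and Wiese [BW].
- Requiring integrality only on fast machines follows Jansen [J].

We also use the following theorem, in the form stated in [JM].

**Theorem (Lenstra [L], Kannan [K]).** A mixed integer linear program with $d$ integer variables and encoding size $s$ can be solved in time $d^{O(d)}s^{O(1)}$.

## 2. Preprocessing

Assume that $1/\varepsilon\ge24$ is an integer, and put $\gamma=\varepsilon^2$. It suffices to obtain ratio $1+O(\varepsilon)$. The letter $C$ denotes computable constants that depend only on $\varepsilon$ and $\kappa$.

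**An atom at zero.** Multiply each job's sizes by an independent Bernoulli$(1-\varepsilon)$ variable. For every assignment, $\mathbb EM$ does not increase. By Jensen's inequality it stays at least $1-\varepsilon$ times its old value. So we may assume
$$\Pr(X_{ij}=0)\ge\varepsilon. \tag{1}$$

**Machine classes.** Rescale within each type so that its fastest machine has speed 1. Delete all machines of speed below $\varepsilon/m$. Moving their jobs to the fastest machine of the same type increases the makespan by a factor at most $1+\varepsilon$ in every realization. Then round speeds down to powers of $1+\varepsilon$.

A *class* $g$ consists of the $m_g$ machines with a given type and speed $s_g$. There are $O(\kappa\varepsilon^{-1}\log(m/\varepsilon))$ classes. Write $X_{gj}$ for the time of job $j$ on class $g$. Each type has a machine of speed 1, so
$$d_j:=\min_{g'}\mathbb EX_{g'j}\le s_g\,\mathbb EX_{gj}\qquad\text{for every }g. \tag{2}$$

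**Proposition 2.** There is an algorithm with running time $f(\varepsilon,\kappa)|I|^{O(1)}$ that, on a preprocessed instance, either fails or returns an assignment $\sigma$ and a number $U\ge\mathbb EM(\sigma)$. If $\mathrm{OPT}\le\varepsilon$, it does not fail and $U\le\mathrm{OPT}+250\gamma$.

*Proof of Theorem 1.* Let $d^*=\max_jd_j$, so that $d^*\le\mathrm{OPT}\le nd^*$. The case $d^*=0$ is trivial. Otherwise, run Proposition 2 with all sizes divided by $\omega=2^id^*/\varepsilon$, for $i=0,\dots,\lceil\log_2n\rceil$. Output the assignment with the smallest $\omega U$. Some $\omega$ satisfies $\varepsilon/2\le\mathrm{OPT}/\omega\le\varepsilon$, and for it $\omega U\le(1+500\varepsilon)\mathrm{OPT}$. ∎

The rest of the paper proves Proposition 2.

## 3. Simplifying the objective

In this section, fix an assignment $\sigma$ of any subset of the jobs.

### Truncation

Let $\bar X_{gj}=\min(X_{gj},\frac12)$ and $e_{gj}=\mathbb E(X_{gj}-\frac12)^+$. Let $L_i$ and $\bar L_i$ be the original and truncated loads of machine $i$, and let $\bar M=\max_i\bar L_i$. Let $e(\sigma)$ be the sum of $e_{gj}$ over the assigned jobs, each on its assigned class. Put
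$$\Psi(\sigma)=\mathbb E\min(\bar M,1)+e(\sigma).$$

**Lemma 3.**

(a) If $\mathbb EM\le\varepsilon$, then $\Psi\le\mathbb EM+3\gamma$.

(b) If $\Psi\le1/8$, then $\mathbb EM\le\Psi+24\Psi^2$.

*Proof.* (a) Call machine $i$ *heavy* if $L_i>\frac12$. Heavy machines have $\bar L_i\ge\frac12$, and the others have $\bar L_i=L_i\le\frac12$. Hence $\bar M+\sum_i(L_i-\bar L_i)$ equals $M$ if no machine is heavy, and is at most $\sum_{i\text{ heavy}}L_i$ otherwise.

By Markov's inequality, no machine is heavy with probability at least $1-2\varepsilon$. The loads are independent, so
$$\mathbb E[M;\text{ some machine is heavy}]\ge\sum_i\mathbb E[L_i;\text{ only $i$ is heavy}]\ge(1-2\varepsilon)\sum_i\mathbb E[L_i;\ i\text{ is heavy}].$$
Thus $\Psi\le\mathbb EM/(1-2\varepsilon)\le\mathbb EM+3\gamma$.

(b) We use the Hoffmann-Jørgensen stopping argument. Let $q_i=\Pr(\bar L_i>\frac14)$, and reveal the jobs of machine $i$ in order. When the truncated partial sum first exceeds $\frac14$, it is at most $\frac34$. Therefore
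$$\Pr(\bar L_i>u+\tfrac34)\le q_i\Pr(\bar L_i>u)\qquad(u\ge0).$$
Iterating gives $\Pr(\bar L_i>\frac14+\frac34\ell)\le q_i^{\ell+1}$, and so $\mathbb E(\bar L_i-1)^+\le\frac34q_i^2/(1-q_i)$.

Let $q=\Pr(\bar M>\frac14)\le4\Psi\le\frac12$. Then $q_i\le q$ and
$$\sum_i\frac{q_i}{1-q_i}\le\prod_i\frac1{1-q_i}-1=\frac q{1-q}\le2q.$$
Hence $\mathbb EM\le\Psi+\sum_i\mathbb E(\bar L_i-1)^+\le\Psi+\frac32q^2\le\Psi+24\Psi^2$. ∎

### Splitting a job into two independent parts

We want to write each job as a tiny variable plus an *independent* lattice variable. A single cutoff between the two can lose a constant factor, so we average over several cutoffs.

Let $r=1/\varepsilon$. For each *view* $k\in[r]$, put $K_k=100\cdot2^k/\gamma^3$ and $\delta_k=1/K_k$. Let $K=K_r$. For a truncated size $\bar X$, define:

- $B^k=(\lfloor\bar X/\delta_k\rfloor-1)^+$, an integer in $[0,K_k]$.
- $S^k=\bar X$ if $\bar X<\delta_k$. Otherwise $S^k$ is a fresh sample from the law of $\bar X$ conditioned on $\bar X<\delta_k$. This law exists by (1).
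- $Y^k=S^k+\delta_kB^k$.

The variable $B^k$ is a function of $\bar X$ that vanishes on $\{\bar X<\delta_k\}$. So $S^k$ has the same conditional law given every value of $B^k$, and **$S^k$ and $B^k$ are independent**. Also,
$$0\le\bar X-Y^k\le2\delta_k\mathbf 1[\bar X\ge\delta_k]. \tag{3}$$

A subscript $J$ denotes summation over a job set $J$, as in $Y^k_J$. Let $M^k$ be the makespan with sizes $Y^k$. Throughout, $t$ ranges over $\{\gamma,2\gamma,\dots,1\}$. These numbers are multiples of every $\delta_k$. We write $\operatorname{avg}$ for the average over all pairs $(k,t)$.

**Lemma 4.**
$$(1-4\varepsilon)\,\mathbb E\min(\bar M,1)\le\gamma+\operatorname{avg}\Pr(M^k\ge t),$$
$$\operatorname{avg}\Pr(M^k\ge t-\gamma)\le\gamma+\mathbb E\min(\bar M,1).$$

*Proof.* By (3), $\sum_k(\bar X-Y^k)\le2\sum_{k:\delta_k\le\bar X}\delta_k\le4\bar X$. Summing over the jobs of a machine that attains $\bar M$ gives $\frac1r\sum_kM^k\ge(1-4\varepsilon)\bar M$ in every realization.

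Since $M^k\le\bar M$, we have $\min(M^k,1)\ge(M^k/\bar M)\min(\bar M,1)$ whenever $\bar M>0$. Therefore
$$(1-4\varepsilon)\min(\bar M,1)\le\frac1r\sum_k\min(M^k,1)\le\min(\bar M,1).$$
Take expectations, and compare $\mathbb E\min(M^k,1)=\int_0^1\Pr(M^k\ge u)\,du$ with its lower and upper Riemann sums of mesh $\gamma$. Each is within $\gamma$ of the integral. ∎

## 4. Two multiplicative tail estimates

From now on, $N\ge2$ is a power of two and $\lambda_N=(4/\gamma)\log_2N$.

### The tiny parts

The *effective size* of a variable $S_j$ at slope $\lambda>0$ is $\beta_j(\lambda)=\lambda^{-1}\ln\mathbb Ee^{\lambda S_j}$. Put $\beta_j(0)=0$. For an independent sum $S=\sum_jS_j$, Chernoff's bound reads
$$\Pr(S\ge u)\le\exp\Big(\lambda\Big(\sum_j\beta_j(\lambda)-u\Big)\Big). \tag{4}$$
Cramér's change of measure shows that some slope makes this bound essentially exact.

**Lemma 5.** Let $S_j\in[0,\delta]$ be independent, where $\delta\le\gamma^3/100$, and let $0<u\le1$. There is an integer $\lambda\in[0,\lambda_N]$ with
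$$\exp\Big(\lambda\Big(\sum_j\beta_j(\lambda)+\frac\gamma2-u\Big)\Big)\le\min\Big\{1,\ (1+\gamma)\Pr(S\ge u-\gamma)+\frac1N\Big\}.$$

*Proof.* Put $x=u-\gamma$ and $\Lambda(\lambda)=\ln\mathbb Ee^{\lambda S}$. The left side is $\exp(\Lambda(\lambda)-\lambda(x+\gamma/2))$. It equals 1 at $\lambda=0$, so it suffices to satisfy the second bound. If $x\le0$, take $\lambda=0$. Assume $x>0$.

Under the tilted measure with density $e^{\lambda S-\Lambda(\lambda)}$, the $S_j$ remain independent and lie in $[0,\delta]$. So $S$ has mean $\Lambda'(\lambda)$ and variance $\Lambda''(\lambda)\le\delta\Lambda'(\lambda)$. In particular, $\Lambda'(\lambda+1)\le e^\delta\Lambda'(\lambda)$.

If $\Lambda'(\lambda_N)<x+\gamma/4$, then by convexity the left side at $\lambda_N$ is at most $e^{-\lambda_N\gamma/4}\le1/N$. Otherwise, let $\lambda\ge0$ be the least integer with $\mu:=\Lambda'(\lambda)\ge x+\gamma/4$.

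If $\lambda=0$, Chebyshev's inequality gives
$$\Pr(S<x)\le\frac{\delta\mu}{(\mu-x)^2}\le\frac{16\delta}{\gamma^2}\le\frac\gamma2,$$
because $\mu/(\mu-x)^2$ is decreasing for $\mu>x$. Hence $(1+\gamma)\Pr(S\ge x)\ge1$.

If $\lambda\ge1$, then $\mu\le e^\delta(x+\gamma/4)\le x+\gamma/3\le1$. By Chebyshev's inequality, the tilted probability of $x\le S\le x+\gamma/2$ is at least $1-36\delta/\gamma^2\ge1-\gamma/2$. Undoing the tilt gives
$$\Pr(S\ge x)\ge(1-\gamma/2)\,e^{\Lambda(\lambda)-\lambda(x+\gamma/2)}.$$
Finally, $(1+\gamma)(1-\gamma/2)\ge1$. ∎

### The lattice parts

A *cloud* of intensity $w\in\mathbb R_{\ge0}^K$ contains Poisson$(w_a)$ points of value $a$, independently for each $a\in[K]$. Let $\operatorname{Max}(w)$ be its largest value, or 0 if it is empty. Let $\operatorname{Sum}(w)$ be the sum of its values. Different terms in a formula use independent clouds.

Both variables are stochastically increasing in $w$. Also $\operatorname{Max}\le\operatorname{Sum}$ for any one cloud, and $\operatorname{Sum}(w)+\operatorname{Sum}(w')$ has the law of $\operatorname{Sum}(w+w')$. Any variable $B\in\{0,\dots,K\}$ with $\Pr(B=0)>0$ has the law of $\operatorname{Max}(w)$, where
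$$w_a=\ln\frac{\Pr(B\le a)}{\Pr(B\le a-1)}. \tag{5}$$

Put $R=K^2/\gamma$ and $Q=RK^2/\gamma$. The next lemma says that once the $Q$ largest jobs in each coordinate are set aside, the others can be pooled into one cloud, with room to spare.

**Lemma 6.** Let $J$ be the disjoint union of $J_1$ and $J_0$. Let $w_j$ ($j\in J$) and $\theta$ lie in $\mathbb R_{\ge0}^K$. Suppose that

- $w_j\le\theta$ for all $j\in J_0$, and
- whenever $\theta_a>0$, at least $Q$ jobs $j\in J_1$ have $w_{ja}\ge\theta_a$.

Put
$$B=\sum_{j\in J}\operatorname{Max}(w_j),\qquad B^\circ=\sum_{j\in J_1}\operatorname{Max}(w_j)+\operatorname{Sum}\Big(\sum_{j\in J_0}w_j+R\theta\Big).$$
Then $(1-\gamma/2)(1-\gamma)\Pr(B^\circ\ge b)\le\Pr(B\ge b)$ for every $b\in[K]$.

*Proof.* **Step 1: undo the pooling.** Introduce $R$ dummy jobs of intensity $\theta$. Realize the pooled cloud in $B^\circ$ as the union of the clouds of $J_0$ and of the dummies. Let $B^+$ be $B$ plus the $R$ dummy maxima.

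Condition on the clouds of $J_1$ and on the number of pooled points of each value. The owners of the pooled points are then independent. A point of value $a$ has any given owner with probability at most $\theta_a/(R\theta_a)=1/R$.

If $B^\circ\ge b$, fix at most $K$ pooled points that, together with the maxima of $J_1$, total at least $b$. Their owners are distinct with probability at least $1-K^2/(2R)$, and in that case $B^+\ge b$. Hence
$$\Pr(B^+\ge b)\ge(1-\gamma/2)\Pr(B^\circ\ge b).$$

**Step 2: remove the dummies.** A dummy maximum is at most the sum of the distinct values in its cloud. So $B^+$ is at most $B$ plus at most $RK$ further independent variables. Each of these equals some $a$ with probability $1-e^{-\theta_a}>0$, and is 0 otherwise.

Add these variables to $B$ one at a time. Let $W$ be the current sum, and let the next variable $\xi$ equal $a$ with probability $q=1-e^{-\theta_a}$. Then
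$$\Pr(W+\xi\ge b)=\Pr(W\ge b)+q\Pr(b-a\le W<b).$$
Choose a set $G\subseteq J_1$ of $Q$ jobs with $w_{ja}\ge\theta_a$. Their summands $B_j$ in $W$ satisfy $\Pr(B_j\ge a)\ge q$. When $W<b$, at least $Q-K$ of these summands vanish. Therefore
$$\begin{aligned}(Q-K)\,q\Pr(b-a\le W<b)&\le\sum_{j\in G}q\Pr(b-a\le W-B_j<b)\\&\le\sum_{j\in G}\Pr(b-a\le W-B_j<b,\ B_j\ge a)\\&\le K\Pr(W\ge b).\end{aligned}$$
For the last step, suppose one of the events in the sum occurs. Then $W\ge b$, and $W$ has at most $b\le K$ nonzero summands. So at most $K$ of the events occur together.

Thus $\Pr(W\ge b)\ge(1-K/Q)\Pr(W+\xi\ge b)$. Since $(1-K/Q)^{RK}\ge1-\gamma$, the lemma follows. ∎

## 5. Templates

Put
$$D=2\sum_kK_k\le4K,\qquad P=DQ,\qquad\eta=\frac\gamma K,\qquad\rho=\frac1{2NK(P+1+2D)},$$
and let $\Gamma=\{\rho(1+\eta)^i:i=0,1,\dots\}\cap[0,2K]$.

**Features.** A *slope vector* $\lambda$ has an integer $\lambda_{ka}\in[0,\lambda_N]$ for each $k\in[r]$ and $a\in[K_k]$. Given $\lambda$ and a class $g$, job $j$ has a feature vector $v_j\in\mathbb R^D_{\ge0}$. It has two coordinates for each pair $(k,a)$:

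- the intensity $w_a$ of $B^k_{gj}$, given by (5);
- the effective size of $S^k_{gj}$ at slope $\lambda_{ka}$.

For computation, fix rational vectors $\tilde v_j$ with $v_j<\tilde v_j\le v_j+\rho/n$ in each coordinate.

**Templates.** A template of precision $N$ consists of a slope vector $\lambda$ and the following vectors in $\Gamma^D$: *slots* $z^1,\dots,z^P$, a *cap* $\theta$, and a *budget* $V$. The set $\mathcal T_N$ of these templates satisfies
$$|\mathcal T_N|\le(C\log N)^C. \tag{6}$$
This bound does not depend on $n$ or $m$.

A job set $J$ *fits* a template on class $g$ if at most one job can be placed in each slot so that:

- a job $j$ placed in slot $\ell$ has $\tilde v_j\le z^\ell$;
- the remaining *bulk* jobs satisfy $\tilde v_j\le\theta$ and $\sum_{j\text{ bulk}}\tilde v_j\le V$.

The set *nearly fits* if this holds with $V$ replaced by $V^+=V+2D\theta$.

**The risk of a template.** Fix a template $T$ and a view $k$. Using the intensity coordinates of view $k$, padded with zeros, let
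$$\hat B=\sum_{\ell=1}^P\operatorname{Max}(z^\ell)+\operatorname{Sum}(V^+).$$
Let $A_a$ be the effective-size coordinate $(k,a)$ of $\sum_\ell z^\ell+V^+$. Define
$$\varphi(a)=\min\{1,\ e^{\lambda_{ka}(A_a-a\delta_k)}\}\quad(1\le a\le K_k),\qquad\varphi(a)=1\quad(a\le0),$$
and put $c_{kt}=\mathbb E\,\varphi(t/\delta_k-\hat B)\in[0,1]$.

The function $\psi(c)=-\ln(1-c/(1+5\gamma))$ is increasing and $\frac1{5\gamma}$-Lipschitz on $[0,1]$. Fix rationals $h_{kt}(T)$ with
$$\psi(c_{kt})\le h_{kt}(T)\le\psi(c_{kt})+\frac2{5\gamma N}.$$
They can be computed in time $(C\log N)^C$, because $c_{kt}$ involves only the probabilities $\Pr(\hat B=b)$ for $b<K$.

**Proposition 7.** Fix a class $g$ and a job set $J$.

(a) If $J$ nearly fits $T$, then for all $k,t$,
$$\Pr(Y^k_J\ge t)\le(1+5\gamma)\big(1-e^{-h_{kt}(T)}\big).$$

(b) If $\sum_{j\in J}\mathbb EX_{gj}\le\varepsilon$, then $J$ fits some $T\in\mathcal T_N$ such that, for all $k,t$,
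$$h_{kt}(T)\le-\ln\Pr(Y_J^k<t-\gamma)+\frac1{\gamma N}.$$
Here $-\ln0=\infty$.

*Proof.* (a) The variable $B_J^k$ is independent of $S^k_J$ and stochastically dominated by $\hat B$. By (4), $\Pr(S_J^k\ge a\delta_k)\le\varphi(a)$. Hence $\Pr(Y_J^k\ge t)\le c_{kt}$, and $c_{kt}=(1+5\gamma)(1-e^{-\psi(c_{kt})})$.

(b) **Construction.** Choose $\lambda_{ka}$ by applying Lemma 5 to $S_J^k$ with $u=a\delta_k$.

Every effective-size coordinate of $\sum_{j\in J}v_j$ is at most 1. Indeed, it is 0 if its slope is 0, and otherwise the bound 1 in Lemma 5 applies. Every intensity coordinate of this sum is at most $K$, because by (1),
$$\sum_aw_a=-\ln\Pr(B^k_{gj}=0)\le\frac{\Pr(B^k_{gj}>0)}\varepsilon\le\frac{K\,\mathbb EX_{gj}}\varepsilon$$
for each job $j$.

For each of the $D$ coordinates, select the $Q$ jobs of $J$ with the largest values of $v_j$ in that coordinate, or all jobs if $|J|<Q$. Let $J_1$ be the set of selected jobs, and let $J_0=J\setminus J_1$. Define the following *exact* data:

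- one slot $v_j$ for each $j\in J_1$, and zero vectors for the other slots;
- the cap $\theta^\circ$, the coordinatewise maximum of $v_j$ over $J_0$ (zero if $J_0=\emptyset$);
- the budget $\sum_{j\in J_0}v_j$.

In every coordinate where $\theta^\circ$ is positive, at least $Q$ jobs of $J_1$ have value at least $\theta^\circ$.

Obtain $T$ by replacing each exact entry $x\in[0,K]$ by the least element of $\Gamma$ that is at least $x+\rho$. This element is at most $(1+\eta)x+2\rho$. The margin $\rho$ covers the differences between $v_j$ and $\tilde v_j$, so $J$ fits $T$. Now fix a view $k$.

**The tiny part.** Let $\beta\le1$ be the effective-size coordinate $(k,a)$ of $\sum_{j\in J}v_j$. The same coordinate of $\theta^\circ$ is at most $1/Q$. Hence
$$A_a\le(1+\eta)(\beta+2D/Q)+2\rho(P+1+2D)\le\beta+\eta+\frac{4D}Q+\frac1K\le\beta+\frac\gamma2.$$
Lemma 5 now gives
$$\varphi(a)\le(1+\gamma)\Pr(S_J^k\ge a\delta_k-\gamma)+1/N. \tag{7}$$
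This also holds for $a\le0$.

**The lattice part.** We claim that for every integer $b\le K$,
$$\Pr(\hat B\ge b)\le(1+3\gamma)\Pr(B_J^k\ge b)+1/N. \tag{8}$$
This is trivial for $b\le0$, so let $b\ge1$. By monotonicity, we may raise each template entry to $(1+\eta)x+2\rho$, where $x$ is the exact entry.

The terms $2\rho$ contribute total intensity at most $2\rho K(P+1+2D)=1/N$. Deleting the corresponding points lowers the probability by at most $1/N$.

Next, keep each remaining point independently with probability $1/(1+\eta)$. This gives clouds with the exact intensities. A total of at least $b$ is always witnessed by at most $K$ points, so this step loses a factor at most $(1+\eta)^K\le e^\gamma$.

Since $2D\le R$, the resulting variable is dominated by the variable $B^\circ$ of Lemma 6, with cap $\theta^\circ$. Finally, $e^\gamma/((1-\gamma/2)(1-\gamma))\le1+3\gamma$. This proves (8).

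**Combining the parts.** Take $\hat B$ independent of $S^k_J$, and let $p=\Pr(Y_J^k\ge t-\gamma)$. Apply (7) conditionally on $\hat B$, and then (8) conditionally on $S_J^k$:
$$c_{kt}\le(1+\gamma)\Pr(S_J^k+\delta_k\hat B\ge t-\gamma)+\frac1N\le(1+5\gamma)p+\frac3N.$$
Put $c'=\min\{c_{kt},(1+5\gamma)p\}$. Then $\psi(c')\le-\ln(1-p)$ and $\psi(c_{kt})\le\psi(c')+3/(5\gamma N)$. Adding the error $2/(5\gamma N)$ allowed in $h_{kt}$ proves (b). ∎

## 6. Rounding fractional fits

For a class $g$ and a template $T$, write $z^0=\theta$. Let $\mathcal C(g,T)$ be the set of pairs $(x,y)\in\mathbb R^n_{\ge0}\times\mathbb R_{\ge0}$ that admit a decomposition $x=\sum_{\ell=0}^Px^{(\ell)}$ into nonnegative vectors with
$$x_j^{(\ell)}=0\ \text{ unless }\tilde v_j\le z^\ell,\qquad\sum_jx_j^{(\ell)}\le y\quad(\ell\ge1),\qquad\sum_jx_j^{(0)}\tilde v_j\le yV.$$
This is a convex cone. It contains $(\mathbf 1_J,1)$ whenever $J$ fits $T$. Since $\tilde v_j>0$, the value $y=0$ forces $x=0$.

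We also allow a job to be *dumped*, at cost $d_j$.

**Lemma 8.** Suppose some machines $i$, of classes $g_i$, are given templates $T_i$ and points $(x^i,1)\in\mathcal C(g_i,T_i)$. Suppose $\sum_ix^i+x^{\rm dump}=\mathbf 1$ with $x^{\rm dump}\ge0$. Then one can partition the jobs, in polynomial time, into sets $J_i$ and $J_{\rm dump}$ such that each $J_i$ nearly fits $T_i$ and
$$\sum_i\sum_{j\in J_i}e_{g_ij}+\sum_{j\in J_{\rm dump}}d_j\le\sum_{i,j}e_{g_ij}x^i_j+\sum_jd_jx_j^{\rm dump}.$$

*Proof.* Consider the LP that assigns each job, at minimum cost, to its admissible slots and bulks or to the dump. It has one equation per job, one inequality per slot, and $D$ budget inequalities per machine. The hypothesis gives a feasible solution whose cost is the right side above.

Repeatedly compute an optimal vertex and apply one of these rules:

1. Delete a variable equal to 0.
2. If a variable equals 1, assign that job permanently and update the right-hand sides.
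3. If a machine has at most $2D$ remaining bulk variables, drop its budget inequalities, if it still has them.

No rule destroys feasibility or increases the total cost. After rule 3, the machine receives at most $2D$ more bulk jobs, each bounded by its cap. So every final set nearly fits.

Suppose that jobs remain and no rule applies. Then all remaining variables, say $E$ of them, lie in $(0,1)$. Each job has at least two variables, so there are at most $E/2$ job equations.

Each tight slot constraint that still has variables has at least two. Each remaining group of $D$ budget inequalities has more than $2D$ variables. These sets of variables are pairwise disjoint. So if any budget inequalities remain, the tight constraints have rank less than $E$, which is impossible at a vertex.

If none remain, the LP is a bipartite assignment LP with integer right-hand sides. Its vertices are integral, which is again a contradiction. ∎

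## 7. Proof of Proposition 2

### The algorithm

Let $N_1$ be the least power of two with $N_1\ge m/\gamma^2$. Let $N_2$ be the least power of two for which
$$\Pi=\{\text{classes}\}\times\mathcal T_{N_1}\times\mathcal T_{N_2}\qquad\text{satisfies}\qquad|\Pi|\le\gamma^2N_2. \tag{9}$$
By (6), $N_2$ exists and $N_2\le(C\log|I|)^C$. Call a class $g$ *fast* if $s_g\ge1/N_2$, and *slow* otherwise.

For $\pi=(g,T,T')\in\Pi$, call $T$ the fine template and $T'$ the coarse template. Put
$$h^\pi_{kt}=\max\Big\{h_{kt}(T),\ h_{kt}(T')-\frac1{\gamma N_2}\Big\}.$$

Enumerate all vectors $H=(H_{kt})$ with entries in $\{\gamma,2\gamma,\dots,1/\gamma,\infty\}$. For each $H$, solve the following program in variables $(x^\pi,y^\pi)$, where $\pi=(g,T,T')$ throughout:

$$\begin{aligned}
\text{minimize}\quad&\textstyle\sum_\pi\sum_je_{gj}x^\pi_j\\
\text{(i)}\quad&(x^\pi,y^\pi)\in\mathcal C(g,T)\cap\mathcal C(g,T')&&\text{for all }\pi,\\
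\text{(ii)}\quad&\textstyle\sum_jx_j^\pi\,\mathbb EX_{gj}\le y^\pi&&\text{for all }\pi,\\
\text{(iii)}\quad&\textstyle\sum_\pi x^\pi=\mathbf 1,\\
\text{(iv)}\quad&\textstyle\sum_{T,T'}y^{(g,T,T')}=m_g&&\text{for all }g,\\
\text{(v)}\quad&\textstyle\sum_\pi y^\pi h^\pi_{kt}\le H_{kt}&&\text{for all }k,t,\\
\text{(vi)}\quad&\textstyle\sum_Ty^{(g,T,T')}\in\mathbb Z&&\text{for all fast $g$ and all }T'.
\end{aligned}$$

The two cone memberships in (i) use separate auxiliary variables. Let $\operatorname{val}(H)$ be the optimum, or $\infty$ if the program is infeasible. Compute a rational $F(H)$ with
$$\operatorname{avg}(1-e^{-H_{kt}})\le F(H)\le\operatorname{avg}(1-e^{-H_{kt}})+\gamma.$$

Let $\Phi=\min_H\big(F(H)+\operatorname{val}(H)\big)$. If $\Phi>2\varepsilon$, fail. Otherwise, round a minimizing solution as described below and report $U=\Phi+240\gamma$.

### The program has a good solution

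Suppose $\mathrm{OPT}\le\varepsilon$, and consider an optimal assignment $\sigma^*$. Every machine has expected load at most $\varepsilon$. Apply Proposition 7(b) to each machine twice, with precisions $N_1$ and $N_2$. This gives each machine a triple $\pi$.

Let $y^\pi$ count the machines with triple $\pi$, and let $x^\pi$ indicate their jobs. Constraints (i)–(iv) and (vi) hold, and the objective equals $e(\sigma^*)$.

A machine with job set $J$ and triple $\pi$ satisfies
$$h^\pi_{kt}\le-\ln\Pr(Y_J^k<t-\gamma)+\frac1{\gamma N_1}.$$
Sum over the machines. By independence and the choice of $N_1$,
$$\sum_\pi y^\pi h_{kt}^\pi\le H^*_{kt}+\gamma,\qquad\text{where }H^*_{kt}=-\ln\Pr(M^k<t-\gamma).$$

Let $H_{kt}$ be the least allowed value that is at least $H^*_{kt}+\gamma$. Then (v) holds. Either $H_{kt}\le H^*_{kt}+2\gamma$, or $H^*_{kt}>1/\gamma-\gamma$ and so $e^{-H^*_{kt}}\le2\gamma$. In both cases,
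$$1-e^{-H_{kt}}\le\Pr(M^k\ge t-\gamma)+2\gamma.$$
Lemmas 4 and 3(a) now give
$$\Phi\le\Psi(\sigma^*)+4\gamma\le\mathrm{OPT}+7\gamma\le2\varepsilon.$$
So the algorithm does not fail, and $U\le\mathrm{OPT}+247\gamma$.

### Rounding

Now assume only that $\Phi\le2\varepsilon$. Fix $H$ and a solution attaining $\Phi$. Distribute each $(x^\pi,y^\pi)$ with $y^\pi>0$ as follows, where $\{y\}$ denotes the fractional part of $y$.

1. Open $\lfloor y^\pi\rfloor$ machines of class $g$ with the *fine* template $T$. Give each the fractional job set $x^\pi/y^\pi$. What is left is the *remainder* $\{y^\pi\}\cdot(x^\pi/y^\pi,1)$.
2. For each fast class $g$ and each $T'$, add up the remainders of $(g,T,T')$ over all $T$. The sum $(x',y')$ lies in the cone $\mathcal C(g,T')$, and $y'$ is an integer by (vi). If $y'>0$, open $y'$ machines of class $g$ with the *coarse* template $T'$, and give each $x'/y'$.
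3. Send the remainders of slow classes to the dump.

By (iv), at most $m_g$ machines of class $g$ are opened. Let $T_i$ be the template of opened machine $i$. By the definition of $h^\pi$, constraint (v), and (9),
$$\sum_ih_{kt}(T_i)\le\sum_\pi\Big(\lfloor y^\pi\rfloor h^\pi_{kt}+\{y^\pi\}\Big(h^\pi_{kt}+\frac1{\gamma N_2}\Big)\Big)\le H_{kt}+\gamma. \tag{10}$$

By (2) and (ii), the dumped remainder of a slow triple costs at most $s_g\{y^\pi\}\le1/N_2$. So the fractional dump costs at most $|\Pi|/N_2\le\gamma$.

Lemma 8 now gives a set $J_{\rm dump}$ and an assignment $\sigma'$ of the other jobs. Every machine's job set nearly fits its template, and
$$e(\sigma')+\sum_{j\in J_{\rm dump}}d_j\le\operatorname{val}(H)+\gamma. \tag{11}$$
Obtain $\sigma$ from $\sigma'$ by putting each dumped job $j$ on a machine where its expected time is $d_j$.

### The value of the assignment

Fix $(k,t)$. Let $p_i$ be the probability that machine $i$ has load at least $t$ in view $k$ under $\sigma'$. Mark each machine independently with probability $1/(1+5\gamma)$, and consider the event that some marked machine has load at least $t$. This gives the first inequality below, and Proposition 7(a) and (10) give the second:
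$$\frac{\Pr(M^k\ge t)}{1+5\gamma}\le1-\prod_i\Big(1-\frac{p_i}{1+5\gamma}\Big)\le1-e^{-H_{kt}-\gamma}.$$
Hence $\Pr(M^k\ge t)\le1-e^{-H_{kt}}+7\gamma$.

We have $F(H)+8\gamma\le3\varepsilon$ and $1/(1-4\varepsilon)\le1+5\varepsilon$. So Lemma 4 gives, for $\sigma'$,
$$\mathbb E\min(\bar M,1)\le(1+5\varepsilon)(F(H)+8\gamma)\le F(H)+23\gamma.$$
Together with (11), this yields
$$\Psi(\sigma')+\sum_{j\in J_{\rm dump}}d_j\le\Phi+24\gamma\le3\varepsilon\le\frac18.$$
Lemma 3(b) therefore applies to $\sigma'$, and
$$\mathbb EM(\sigma)\le\mathbb EM(\sigma')+\sum_{j\in J_{\rm dump}}d_j\le\Phi+24\gamma+24(3\varepsilon)^2=U.$$

### Running time

There are at most $C$ vectors $H$. Each program can be written down in time $(C\log|I|)^C\,|I|^{O(1)}$, including the rational approximations $\tilde v_j$ and $h_{kt}$. The same bound holds for the rounding.

There are $O(\kappa\varepsilon^{-1}\log N_2)$ fast classes. So the number of integer variables needed for (vi) is
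$$d\le C\log N_2\cdot|\mathcal T_{N_2}|\le(C\log\log|I|)^C.$$
For fixed $\varepsilon$ and $\kappa$, both $d^{O(d)}$ and $(C\log|I|)^C$ are $|I|^{o(1)}$. Each is therefore at most $f'(\varepsilon,\kappa)\,|I|$ for a computable $f'$. By the Lenstra–Kannan theorem, the total time is $f(\varepsilon,\kappa)\,|I|^{O(1)}$.

This proves Proposition 2, and with it Theorem 1. ∎
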